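# The energy identity and an L¹ Hessian estimate for the harmonic map heat flow in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the harmonic map heat flow from a Euclidean domain of dimension m ≥ 3 into an arbitrary closed manifold. We bound the space-time L¹ norm of the Hessian in terms of the energy. We then prove the energy identity: at all but countably many times, the density of the defect measure is a finite sum of energies of harmonic spheres, whose images have connected union. The identity also holds at the first singular time.

## 1. Introduction

Let N ⊂ ℝⁿ be a smooth closed manifold with second fundamental form II. Let m ≥ 3 and **k = m − 2**. We consider smooth solutions, on open subsets of ℝᵐ, of

$$\partial_tu=\Delta u+\mathrm{II}(u)(\nabla u,\nabla u).\tag{1.1}$$

### Previous results

In dimension two, the energy identity and the no-neck property for the flow are due to Qing, Ding–Tian, Qing–Tian and Lin–Wang [Q, DT, QT, LW1]. The W^{2,1} estimate is due to Lamm–Sharp [LS].

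For *stationary harmonic maps* with m ≥ 3, Lin [L] proved that the defect measure is k-rectifiable. Lin–Rivière [LR] proved the W^{2,1} estimate and the energy identity for sphere targets. Rivière [R] asked whether the W^{2,1} estimate, and the Hardy space estimate behind it, hold for all targets. Naber–Valtorta [NV2] proved the energy identity for all targets. Two preprints of December 2026 [X1, X2] prove the W^{2,1} estimate for all targets. (I have seen only excerpts of these two and cannot compare methods.)

For the *flow* with m ≥ 3, Lin–Wang [LW2] proved rectifiability of the defect measure at almost every time. They proved the energy identity at almost every time when N is a round sphere. To my knowledge the case of general N has remained open. The stationary theorems do not apply to time slices: their tension field is controlled only in L², which is supercritical for m > 4.

### New results

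**Theorem A.** Let u be a smooth solution of (1.1) on B₃ × [−3,0] with ∫|∇u(t)|² ≤ E for all t. Then, for every integer l ≥ 2 and every ψ ∈ C_c^∞(B₁),

$$\int_{-1}^0\!\int_{B_1}|\nabla^lu|^{2/l}\le C(m,N,E,l),\qquad \int_{-1}^0\|\nabla(\psi\nabla u(t))\|_{\mathscr H^1(\mathbb R^m)}\,dt\le C(m,N,E,\psi),$$

where ℋ¹ is the Hardy space. The same estimates hold for stationary harmonic maps, with ∇ˡu taken on the regular set.

A concentrating harmonic sphere shows that the exponent 2/l is optimal. For stationary maps, the case l = 2 of the first estimate is the theorem of [X1, X2]. The second estimate answers the Hardy space part of Rivière's question.

Now let u_j : U × (0,T] → N be smooth solutions with sup_{j,t} ∫_U |∇u_j(t)|² < ∞. By the local energy identity (2.1) below and Helly's theorem, along a subsequence

$$|\partial_tu_j|^2dx\,dt\rightharpoonup\mathcal D,\qquad u_j(t)\rightharpoonup u(t),\qquad |\nabla u_j(t)|^2dx\rightharpoonup\mu_t=|\nabla u(t)|^2dx+\nu_t$$

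for every t ∈ (0,T]. Here 𝒟 is a Radon measure on U × (0,T].

**Theorem B.** Suppose 𝒟(U × {t}) = 0, which excludes at most countably many t. Then $\nu_t=\Theta\,\mathcal H^k\llcorner\Sigma$ with Σ k-rectifiable. At $\mathcal H^k$-a.e. x ∈ Σ there are finitely many nonconstant harmonic maps ω_i : S² → N such that

$$\Theta(x)=\sum_i\int_{S^2}|\nabla\omega_i|^2\qquad\text{and}\qquad\bigcup_i\omega_i(S^2)\ \text{ is connected.}$$

The ω_i are bubbles at (x,t). That is, in suitable orthonormal coordinates (y,z) ∈ ℝᵏ × ℝ², each ω_i(z) is a subsequential limit of maps u_j(x_j + r_j(y,z), t_j) with (x_j,t_j,r_j) → (x,t,0). The convergence is smooth away from finitely many planes {z = const}.

**Corollary (first singular time).** Let u be a smooth solution on U × (0,T) with bounded energy. Then lim_{t↑T} |∇u(t)|²dx = |∇u(T)|²dx + ν, where ν is as in Theorem B.

Indeed, apply Theorem B at time T to u_j(t) = u(t − 1/j), for which 𝒟 = |∂_t u|² dx dt.

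### Method

We use the idea of Michelat's strong energy quantization [M], which builds on [LR, LaR]. In a neck, every mode except the logarithmic one is summable over scales. The Pohozaev identity, used *at each scale separately*, controls that mode too. One can therefore sum square roots of energies.

For m ≥ 3 the Pohozaev identity contains extra terms from the directions along the concentration set. We show that, after normalising by the flatness of the energy measure, these terms have a favourable sign (§4, Step 6). This gives an excess decay in the style of Allard [A1]. Moments of slices were used in a related way in [DHP].

### Quoted facts

**(F1)** [S, CS] Let u be a smooth solution with energy at most E, and let φ be a cutoff equal to 1 near x. Then

$$r\mapsto r^{-k}\int\varphi^2e^{-|x'-x|^2/4r^2}|\nabla u(x',t-r^2)|^2dx'+Cr$$

is nondecreasing for small r. Also ∫_{B_r(x)} |∇u(t)|² ≤ Λrᵏ on compact subsets of U × (0,T]. The constants depend on u only through E.

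**(F2)** [S, CS] If a smooth solution on B₁ × [−1,0] has sup_t ∫|∇u(t)|² ≤ ε(m,N), then all its derivatives are uniformly bounded on B_{1/2} × [−1/2,0]. The Morrey bound in (F1) and this ε-regularity also hold for stationary harmonic maps [B].

**(F3)** [SU] A finite-energy harmonic map from ℝ² minus a finite set extends smoothly to S². If it is nonconstant, its energy is at least ε_N > 0.

**(F4)** [P] Suppose a Radon measure ν has positive finite k-density Θ at ν-a.e. point. Then ν is k-rectifiable, and at ν-a.e. x its blow-up is Θ(x) times Hausdorff measure on a k-plane.

## 2. Time slices

Let v ∈ W^{1,2}(Ω;N), τ ∈ L²(Ω;ℝⁿ) and 0 ≤ g ∈ L¹(Ω). Put μ = |∇v|²dx and ∂_X v = X·∇v. For B_r(x) ⊂ Ω define

$$\theta(x,r)=\frac{\mu(B_r(x))}{r^k},\qquad d(x,r)=r^{1-k}\!\int_{B_r(x)}\!g,\qquad H(x,r)=\min_{L'}r^{-m}\!\int_{B_r(x)}\!\operatorname{dist}(\cdot,L')^2d\mu,$$

where L′ ranges over affine k-planes. Note that H ≤ θ. If B_s(x′) ⊂ B_r(x), each of these quantities at (x′,s) is at most (r/s)ᵐ times its value at (x,r).

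We call (v,τ,g) **admissible** if the following hold.

**(A1)** Δv + II(v)(∇v,∇v) = τ weakly, and for all compactly supported Lipschitz fields X,

$$\int|\nabla v|^2\operatorname{div}X-2\sum_{i,j}\partial_iX_j\,\partial_iv\cdot\partial_jv=2\int\tau\cdot\partial_Xv.$$

**(A2)** On every ball in Ω, θ ≤ Λ and $r^{2-k}\int_{B_r(x)}|\tau|^2\le d$.

**(A3)** If (θ + d)(x,r) ≤ ε₀, then v is smooth on B_{r/2}(x). On that ball, for all unit vectors e and all i ≥ 0,

$$r^2|\tau|\le C_0\,d(x,r)^{1/2},\qquad r^{i+1}|\nabla^i\partial_ev|\le C_i\Big(r^{-k}\!\int_{B_r(x)}|\partial_ev|^2+d(x,r)\Big)^{1/2}.$$

The constants ε₀ and C_i depend only on m, N, i, and are fixed by Lemma 1. All these notions are invariant under rigid motions and under the rescaling (v, r²τ, r³g)(x + r·).

Smooth flows satisfy

$$\frac d{dt}\int\varphi|\nabla u|^2=-2\int\varphi|\partial_tu|^2-2\int\partial_tu\cdot\partial_{\nabla\varphi}u.\tag{2.1}$$

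In particular, ∬|∂_t u|² is locally bounded in terms of the energy.

**Lemma 1.** Let u be as in Theorem A, let t ∈ [−1,0], and let Ω ⊂ B₂ be a unit ball. Then

$$v=u(t),\qquad \tau=\partial_tu(t),\qquad g=|\partial_tu(t)|^2+\int_0^1s^{-1/2}|\partial_tu(t-s)|^2ds$$

is admissible on Ω, and

$$\int_{-1}^0\!\int_\Omega g\,dx\,dt\le3\int_{-2}^0\!\int_\Omega|\partial_tu|^2\le CE.\tag{2.2}$$

Stationary harmonic maps are admissible with τ = 0 and g = 0.

*Proof.* (A1) follows by integration by parts. (A2) follows from (F1) and r ≤ 1, and (2.2) from Fubini's theorem.

We prove (A3) with d replaced by the smaller quantity

$$D=r^{-k}\int_{t-r^2}^t\int_{B_r(x)}|\partial_tu|^2.$$

Rescale so that r = 1 and (x,t) = (0,0). Apply (2.1) to a squared cutoff and use Gronwall's inequality backwards in time. This gives ∫_{B_{7/8}} |∇u(s)|² ≤ C(θ + D) for s ∈ [−1,0]. For small ε₀, (F2) then bounds all derivatives of u on B_{3/4} × [−1/2,0].

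On this cylinder ∂_t u and ∂_e u solve the linearised equation, a linear parabolic system with smooth bounded coefficients. Interior estimates give |∂_t u| + |∇∂_t u| ≤ C√D on B_{5/8} × [−1/4,0]. Hence the L² norm of ∂_e u there is at most C(‖∂_e v‖_{L²(B₁)} + √D). Interior estimates for ∂_e u now give (A3). The stationary case is the same argument without time. ∎

Fix l ≥ 2. Let ρ(x) be the supremum of those r for which B_r(x) ⊂ Ω, v is smooth on B_r(x), and rⁱ|∇ⁱv| ≤ 1 there for 1 ≤ i ≤ l. Put ρ(x) = 0 if there is no such r.

The function ρ is 1-Lipschitz. By (A3) it is positive at Lebesgue points of |∇v|² + g, and there is K₀ ≥ 1 such that, for balls in Ω,

$$r\ge K_0\rho(x)\ \Longrightarrow\ (\theta+d)(x,r)>\varepsilon_0.\tag{2.3}$$

Where ρ > 0, put

$$a(x)=\max_{1\le i\le l}\ \rho(x)^i\sup_{B_{\rho(x)/2}(x)}|\nabla^iv|\ \le1 .$$

Both theorems rest on the following estimate.

**Theorem C.** Let (v,τ,g) be admissible on B₁, let G = ∫g, and let 0 < q ≤ 2. Then

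$$\int_{B_{1/8}}a^q\rho^{-2}\,dx\le C(m,N,\Lambda,l,q)\,(1+G).$$

## 3. Preliminaries

Write x = (y,z) ∈ ℝᵏ × ℝ², L = {z = 0} and Z = z·∇_z. Let D_r ⊂ ℝ² be the disc of radius r, and let Q_r = B_rᵏ × D_r. Greek indices refer to z.

Taking X = ηz in (A1) gives the Pohozaev identity

$$\int2\eta|\nabla_yv|^2+(Z\eta)|\nabla v|^2-2\,\partial_{\nabla\eta}v\cdot Zv=2\int\eta\,\tau\cdot Zv.\tag{3.1}$$

Taking X = η(z)Y(y), with Y valued in ℝᵏ, gives

$$\int\eta|\nabla v|^2\operatorname{div}Y=2\int\eta\,\nabla Y:(\nabla_yv\otimes\nabla_yv)+2\int(\partial_{\nabla\eta}v+\eta\tau)\cdot\partial_Yv.\tag{3.2}$$

In (3.1), take η = φ₁(y)²φ₂(z) with cutoffs φ₁, φ₂, and absorb the term containing ∇φ₁. This yields

$$\int_{Q_3}|\nabla_yv|^2\le C\int_{Q_4}\big(|z|^2|\nabla v|^2+|\tau|^2\big).\tag{3.3}$$

**Lemma 2.** Consider admissible triples with ∫_B g_j → 0 and μ_j ⇀ μ_∞ on a ball B. Let x_j → x ∈ B.

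- (a) If ρ_j(x_j) → 0, then $\mu_\infty(\bar B_s(x))\ge\varepsilon_0s^k$ for all small s.
- (b) If μ_∞ is absolutely continuous on no neighbourhood of x, then ρ_j(x_j) → 0.
- (c) If ∫_B |∇_y v_j|² → 0, then ∇_y μ_∞ = 0.

*Proof.* Part (a) follows from (2.3). If (b) failed, ∇v_j would be bounded near x along a subsequence. For (c), take X = φe in (A1), with e ∈ ℝᵏ × {0}. ∎

**Lemma 3.** If v is smooth on B₁ and |Δv| ≤ C|∇v| + |τ|, then

$$\int_{B_{3/4}}|\nabla v|^2\le C'\int_{B_1}\big(|z|^2|\nabla v|^2+|\tau|^2\big).\tag{3.4}$$

Consequently, admissible triples satisfy a(x)² ≤ C(H + d)(x,ρ(x)).

*Proof.* Let φ be a cutoff. With L² norms,

$$2\|\varphi\nabla v\|^2=-\int Z(\varphi^2|\nabla v|^2)\le C\,\||z|\nabla v\|\,\big(\|\varphi\nabla v\|+\|\varphi^2\nabla^2v\|\big).$$

Integration by parts gives ‖φ²∇²v‖ ≤ C(‖φ∇v‖ + ‖τ‖), and (3.4) follows.

For the last claim, rescale so that ρ(x) = 1 and apply (3.4) with the optimal plane. If H + d is small, apply (A3) on the balls of radius 1/4 centred in B_{1/2}(x). Otherwise use a ≤ 1. ∎

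**Lemma 4.** In the setting of Theorem C,

$$\int_0^{1/10}\!\int_{B_{1/2}}H(x,r)^3\,\big(d\mu(x)+r^{-2}dx\big)\frac{dr}r\le C(1+G).$$

*Proof.* For r ≤ 3/10, Fubini's theorem and (A2) give

$$\int_{B_{3/5}}d(x,r)\,(d\mu+r^{-2}dx)\le CrG.\tag{3.5}$$

Put $R(x,r)=r^{-m}\int_{B_r(x)}|(\xi-x)\cdot\nabla v(\xi)|^2d\xi$ and φ_r(ξ) = (1 − |ξ − x|²/r²)₊. The field X = φ_r(ξ)(ξ − x) gives

$$r\frac d{dr}\Big(r^{-k}\!\int\varphi_r\,d\mu\Big)\ge4R(x,r)-2\sqrt{\Lambda\, d(x,r)}.$$

Integrating and using (3.5), we obtain

$$\int_0^{3/10}\!\int_{B_{3/5}}R(x,r)\,d\mu(x)\frac{dr}r\le C(1+G).$$

By Fubini's theorem it therefore suffices to prove

$$H(x,r)^3\le C\big(J+d(x,2r)\big),\qquad J:=r^{-k}\int_{B_r(x)}R(x',3r)\,d\mu(x').\tag{3.6}$$

We adapt the L² approximation argument of [NV1]. Assume x = 0, r = 1 and H > 0. Let x̄ be the barycentre of μ on B₁. Choose axes diagonalising ∫_{B₁}(x′ − x̄) ⊗ (x′ − x̄) dμ, with eigenvalues λ₁ ≥ … ≥ λ_m. Then H = λ_{m−1} + λ_m, and

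$$\lambda_i\,\partial_iv(\xi)=\int_{B_1}(x'-\bar x)_i\,(x'-\xi)\cdot\nabla v(\xi)\,d\mu(x').$$

Apply Cauchy–Schwarz and integrate over ξ ∈ B₂. This gives HE′ ≤ CJ, where E′ = Σ_{i<m} ∫_{B₂} |∂_i v|².

Choose x′ ∈ B₁ with R(x′,3) ≤ J/θ ≤ J/H. Use (A1) with X = φ(ξ)(ξ − x′)_m e_m, where φ is a cutoff in B₂ equal to 1 on B₁. Since

$$|(\xi-x')_m|\,|\nabla v|\le|(\xi-x')\cdot\nabla v|+C\sum_{i<m}|\partial_iv|,$$

we obtain θ² ≤ C(E′ + R(x′,3) + d(0,2)). Multiplying by H and using H ≤ θ ≤ Λ proves (3.6). ∎

Part (i) of the next lemma is Allard's strong constancy lemma [A2]; compare [DR].

**Lemma 5.** Let F_j ≥ 0 be bounded in L¹ on a ball B ⊂ ℝᵏ, and suppose ∇F_j = div A_j + W_j.

- (i) If A_j, W_j → 0 in L¹, a subsequence of F_j converges in L¹_loc to a constant.
- (ii) If A_j converges in L¹ and W_j is bounded in L¹, a subsequence of F_j converges in L¹_loc.

*Proof.* (i) After mollifying and shrinking B, we may assume that the data are smooth. Along a subsequence, F_j tends to a constant c in distributions.

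Let R_j be the Newtonian potential of div div(1_B A_j) + div(1_B W_j). Then R_j → 0 in distributions. It also tends to 0 locally in measure, by the weak (1,1) Calderón–Zygmund inequality. The functions F_j − R_j are harmonic, so they tend to c locally uniformly. Hence F_j → c locally in measure, and for test functions φ ≥ 0,

$$\int\varphi|F_j-c|=\int\varphi(F_j-c)+2\int\varphi(c-F_j)_+\to0.$$

(ii) Let Q be a cube of side s, and let B′ be the concentric ball of radius ks. By (i), contradiction and scaling, every F ≥ 0 with ∇F = div A + W satisfies

$$\inf_c\|F-c\|_{L^1(Q)}\le\varepsilon\|F\|_{L^1(B')}+C_\varepsilon\big(\|A\|_{L^1(B')}+s\|W\|_{L^1(B')}\big).$$

Apply this with A = A_j − A′ and W = W_j + div A′, where A′ is smooth and close to lim A_j. Sum over a grid of sufficiently small mesh s. On a given compact set, and for large j, F_j is then within Cε of a bounded subset of a finite-dimensional space. This gives precompactness. ∎

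## 4. Decay of flatness

Fix p ∈ (0,1]. We measure the non-flat balls below scale r by the scale-invariant quantity

$$b_\delta(x,r)=r^{-k}\int_0^r\Big(\frac sr\Big)^{p/2}\big|\{x'\in B_r(x):H(x',s)>\delta\}\big|\,\frac{ds}{s^3}.$$

**Proposition 6.** There are κ = κ(m) ∈ (0,1/100) and δ = δ(m,N,Λ,l,p) > 0 with the following property. Suppose that (v,τ,g) is admissible on Ω ⊃ B_{2r}(x), that κr ≥ K₀ρ(x), and that at (x,r)

$$H\le\delta,\qquad d\le\delta H,\qquad b_\delta\le H^p.$$

Then H(x,κr) ≤ H(x,r)/2.

*Proof.* The constant κ is chosen in Step 7. Suppose there are counterexamples v_j at points x_j with δ_j → 0. Rescale so that r = 10, and put h_j = 10ᵐH(x_j,10). Then 0 < h_j → 0.

By (2.3), μ_j(B_{10κ}(x_j)) is bounded below. So for large j the optimal plane passes within 20κ of x_j. After a rigid motion, this plane is L and |x_j| ≤ 20κ. Using (A2) and (3.3),

$$\int_{Q_4}|z|^2d\mu_j\le h_j,\qquad\int_{Q_4}(g_j+|\tau_j|^2)=o(h_j),\qquad\int_{Q_3}|\nabla_yv_j|^2\le Ch_j.\tag{4.1}$$

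We pass to subsequences freely.

**Step 1: the limit away from L.** Put w_j = h_j^{−1/2}(v_j − const_j), with suitable constants. By (A3) and (4.1), w_j converges smoothly on compact subsets of Q₄∖L. The limit w is an ℝⁿ-valued harmonic function with

$$\int_{Q_4}|z|^2|\nabla w|^2\le1,\qquad\int_{Q_3}|\nabla_yw|^2\le C.\tag{4.2}$$

**Step 2: moments of slices.** Let χ(z) be a smooth, radial, nonincreasing cutoff in D₂, equal to 1 on D₁. For y ∈ B₃ᵏ define

$$M_j=\int\chi|\nabla v_j|^2dz,\qquad P_j=\int\chi\frac{z}{\sqrt{h_j}}|\nabla v_j|^2dz,\qquad V_j=\int\chi\frac{|z|^2}{h_j}|\nabla v_j|^2dz .$$

By (3.2) and (4.1), each has gradient of the form div A_j + W_j with W_j bounded in L¹.

- For M_j, both A_j and W_j tend to 0 in L¹.
- For P_j, A_j → 0 in L¹.
- For V_j, A_j = 2∫χ|z|² ∇_y w_j ⊗ ∇_y w_j dz. This converges in L¹_loc by Step 1, because the region |z| < σ contributes O(σ²).

Apply Lemma 5 to the nonnegative functions M_j, V_j and V_j + 2P_{j,α} + M_j. In L¹_loc and almost everywhere, we obtain

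$$M_j\to\Theta,\qquad P_j\to\Theta f,\qquad V_j\to V.$$

Here Θ is a constant, which is positive by the lower mass bound above, and f is ℝ²-valued. In particular $\mu_j\rightharpoonup\Theta\mathcal H^k\llcorner L$ in Q₃.

**Step 3: almost every slice has a single centre.** Let ℰ_j be the set of y ∈ B₂ᵏ such that H((y,z),s) > 4ᵐδ_j for some |z| ≤ 1 and s ∈ [h_j,1/2]. For such y, z, s, we have H((y,z′),s′) > δ_j whenever |z′ − z| < s and 2s ≤ s′ ≤ 4s. Hence

$$|\mathcal E_j|\,h_j^{p/2}\le C\,b_{\delta_j}(x_j,10)\le Ch_j^p.$$

We may therefore assume Σ|ℰ_j| < ∞.

By Borel–Cantelli, the weak (1,1) maximal inequality and Fatou's lemma, a.e. y ∈ B₂ᵏ has the following property. There are K < ∞ and a subsequence, both depending on y, along which y ∉ ℰ_j and

$$\sup_{0<s\le1}s^{-k}\int_{B^k_s(y)\times D_3}\big(|\nabla_yv_j|^2+g_j\big)\le Kh_j.\tag{4.3}$$

In Steps 3 and 4 we fix such a y, at which the three moments also converge.

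Let c_j minimise ρ_j(y,·) on the closed unit disc, with minimum ρ_j*. Lemma 2(b) gives ρ_j* → 0. Lemma 2(a) then gives c_j → 0.

Take any s_j with max(h_j, 2K₀ρ_j*) ≤ s_j ≤ 1/2, and rescale B_{s_j}((y,c_j)) to B₁. Any limit μ′ of the rescaled measures has three properties:

- It charges $\bar B_{1/2}$, by (2.3).
- It is supported in a k-plane, since y ∉ ℰ_j.
- It is invariant in the y-directions, by (4.3) and Lemma 2(c).

So its support is (ℝᵏ × {z₀}) ∩ B₁ for some |z₀| ≤ 1/2. By Lemma 2(b), ρ_j(y, c_j + s_j z₀)/s_j → 0. By minimality, ρ_j*/s_j → 0. Lemma 2(a) now forces z₀ = 0.

The choice s_j = max(h_j, 2K₀ρ_j*) shows that ρ_j* = o(h_j). Thus the conclusion holds for *every* sequence s_j ∈ [h_j,1/2]. Taking s_j = 2|z − c_j|, we deduce

$$\sup_{h_j\le|z-c_j|\le1/4}\theta\big((y,z),\tfrac12|z-c_j|\big)\to0.\tag{4.4}$$

**Step 4: the second moment.** We claim that

$$V(y)=\Theta|f(y)|^2+I(y),\qquad I(y):=\int\chi|z|^2|\nabla w(y,z)|^2dz.\tag{4.5}$$

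Constants in this step may depend on K. Use the complex coordinate ζ = z − c_j on the annulus h_j ≤ |ζ| ≤ 1/4 in the slice. By (4.3), (4.4) and (A3),

$$|\zeta||\nabla v_j|=o(1),\qquad|\zeta||\nabla_yv_j|+|\zeta|^2\big(|\Delta_yv_j|+|\tau_j|\big)\le C\sqrt{h_j}.$$

Put Φ = ζ∂_ζ v_j and S = max |ζ|^{1/2}|Φ|. The equation for v_j gives

$$|\partial_{\bar\zeta}\Phi|=\tfrac14|\zeta||\Delta_zv_j|\le\big(o(1)S+C\sqrt{h_j}\big)|\zeta|^{-3/2}.$$

For |ζ| ≤ 2h_j we have |Φ| ≤ 1. For |ζ| ≥ 1/8 we have |Φ| ≤ C√h_j, by Step 1. In between, use the Cauchy–Pompeiu formula and the identity ∫_{ℝ²} |ξ|^{−3/2}|ξ − ζ|^{−1} dξ = C|ζ|^{−1/2}. They give

$$|\Phi(\zeta)|\le C\sqrt{h_j}+C\frac{h_j}{|\zeta|}+\big(o(1)S+C\sqrt{h_j}\big)|\zeta|^{-1/2}.$$

Hence S ≤ C√h_j + o(1)S, so |∇w_j|² ≤ C|ζ|^{−3} on the annulus. The disc |ζ| < h_j contributes at most h_j M_j(y) to the following integral. Therefore, for small σ,

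$$\limsup_j\int_{D_\sigma}|z-c_j|^2|\nabla w_j(y,z)|^2dz\le C\sigma.\tag{4.6}$$

Put n_j = c_j/√h_j. By (4.6) and Step 1,

$$V_j-2n_j\cdot P_j+|n_j|^2M_j=\int\chi|z-c_j|^2|\nabla w_j|^2dz\to I(y).$$

Also P_j − n_j M_j → 0. Indeed, the contribution of D_σ is at most C√σ in the limit, by Cauchy–Schwarz and (4.6). The rest is O(√h_j) for fixed σ. Thus n_j → f(y), and (4.5) follows for a.e. y ∈ B₂ᵏ.

**Step 5: f is harmonic, and a sharp lower bound.** Put χ_σ(z) = χ(z/σ) for 0 < σ ≤ 1. Identity (3.2) with η = χz_α/√h_j gives

$$2\int\chi_\sigma\,\partial_\alpha v_j\cdot\partial_Yw_j\to\Theta\int f_\alpha\operatorname{div}Y\tag{4.7}$$

for σ = 1. The same then holds for all σ, since ∇v_j → 0 away from L.

Let φ ∈ C_c^∞(B₂ᵏ). The field X = φχe_α in (A1) shows that the left side of (4.7) tends to 0 when Y = ∇φ. So f is harmonic.

The field X = φχ_σ z_β e_α gives

$$\int\varphi\chi_\sigma\,\partial_\alpha v_j\cdot\partial_\beta v_j\to\frac\Theta2\,\delta_{\alpha\beta}\int\varphi .$$

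From now on let φ ≥ 0. Expand the nonnegative integral

$$\int\varphi\chi_\sigma\Big|\nabla_yw_j+\sum_\alpha\nabla f_\alpha\otimes\partial_\alpha v_j\Big|^2.$$

By (4.7), the mixed term tends to −Θ∫φ|∇f|². The last term tends to (Θ/2)∫φ|∇f|². Hence

$$\liminf_j\ 2\int\varphi\chi_\sigma|\nabla_yw_j|^2\ge\Theta\int\varphi|\nabla f|^2.\tag{4.8}$$

**Step 6: the Pohozaev identity removes the logarithmic mode.** We show that w is harmonic across L in Q₂. Let (r,ϑ) be polar coordinates in z. Let the superscript ⊥ denote subtraction of the mean in ϑ.

By (4.2) and Poincaré's inequality on circles, w^⊥ ∈ L². It is harmonic off L. Any test function ψ satisfies |ψ^⊥| ≤ C|z|, so

$$\Big|\int w^\perp\Delta\psi\Big|=\Big|\int w^\perp\Delta(\chi_\sigma\psi^\perp)\Big|\le C\|w^\perp\|_{L^2(|z|<2\sigma)}\to0 .$$

Thus w^⊥ is smooth across L. In particular, r^{−2}|∂_ϑ w|² is locally integrable.

Write ≈ for equality up to errors that vanish when first j → ∞ and then σ → 0. Divide (3.1), with η = φχ_σ, by h_j. The angular and y-energies of w on the annulus σ < |z| < 2σ tend to 0. Since Zχ_σ ≤ 0, we get

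$$2\int\varphi\chi_\sigma|\nabla_yw_j|^2+\int\varphi\,|Z\chi_\sigma|\,|\partial_rw|^2\approx2\int\chi_\sigma\,Zw_j\cdot\partial_{\nabla\varphi}w_j .$$

To evaluate the right side, use (3.2) with η = χ_σ|z|²/(2h_j) and Y = ∇φ. The term containing ∇Y is O(σ²). The term containing ∇χ_σ is bounded in the limit by C∫_{σ<|z|<2σ} |z||∇w||∇_y w|, which tends to 0 by (4.2). The tension term tends to 0 by (4.1). Hence, by (4.5) and Δf = 0,

$$2\int\chi_\sigma Zw_j\cdot\partial_{\nabla\varphi}w_j\approx\frac12\int\chi_\sigma|z|^2|\nabla w_j|^2\Delta\varphi\approx\frac\Theta2\int|f|^2\Delta\varphi=\Theta\int\varphi|\nabla f|^2 .$$

Comparison with (4.8) gives ∫φ|Zχ_σ||∂_r w|² → 0 as σ → 0. The weight |Zχ_σ| is bounded below on an annulus of fixed ratio at scale σ. Therefore

$$\int_{\sigma<|z|<2\sigma}\varphi|\nabla w|^2\to0\qquad(\sigma\to0).$$

By Cauchy–Schwarz on dyadic annuli, ∇w is locally integrable. Since L has codimension two, w ∈ W^{1,1}_loc(Q₂). Finally, for every test function ψ,

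$$\int\nabla w\cdot\nabla\psi=\lim_{\sigma\to0}\int\psi\,\nabla w\cdot\nabla\chi_\sigma=0.$$

**Step 7: conclusion.** By (3.4) and (4.2), |∇w| ≤ C(m) on B_{1/2}. By (4.5), Θ∫_{B₂ᵏ}|f|² ≤ 1.

Let ℓ be the first-order Taylor polynomial of f at 0, and let s = 30κ. Steps 1, 2 and 4 give

$$\lim_j\frac1{h_j}\int_{Q_s}|z-\sqrt{h_j}\,\ell(y)|^2d\mu_j=\Theta\int_{B_s^k}|f-\ell|^2+\int_{Q_s}|z|^2|\nabla w|^2\le C(m)s^{m+2}.$$

Since B_{10κ}(x_j) ⊂ Q_s, we obtain

$$\limsup_j\frac{H(x_j,10\kappa)}{H(x_j,10)}\le C(m)\kappa^2.$$

Choosing κ with C(m)κ² < 1/2 gives a contradiction. ∎

## 5. Proofs of Theorems C and A

**Proof of Theorem C.** Let p = q/2, let x ∈ B_{1/4} with ρ(x) > 0, and let r ≤ 1/10. If κr ≥ K₀ρ(x), then

$$H(x,\kappa r)^p\le2^{-p}H(x,r)^p+C\,(H^3+d^p+b_\delta)(x,r).$$

Indeed, either Proposition 6 applies or one of its three inequalities fails. In the latter case, use H(x,κr) ≤ κ^{−m}H(x,r).

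We also have H(x,r) ≤ θ(x,r) ≤ C min(1, r²/ρ(x)²). So ∫H^p dr/r is finite, and the scales below K₀ρ(x) contribute at most C. Integrating and absorbing,

$$\int_0^{1/10}H(x,r)^p\frac{dr}r\le C+C\int_0^{1/10}(H^3+d^p+b_\delta)(x,r)\frac{dr}r.$$

Now integrate against μ. Lemma 4 controls the term H³. By (3.5) and Hölder's inequality, ∫d^p dμ ≤ C(rG)^p. By Fubini's theorem, (A2) and Lemma 4,

$$\int_0^{1/10}\!\int_{B_{1/4}}b_\delta\,d\mu\,\frac{dr}r\le C\int_0^{1/10}\big|\{x'\in B_{1/2}:H(x',s)>\delta\}\big|\frac{ds}{s^3}\le C(1+G).$$

Therefore

$$\int_0^{1/10}\!\int_{B_{1/4}}(H+d)^p(x,r)\,d\mu(x)\frac{dr}r\le C(1+G).\tag{5.1}$$

Points with ρ ≥ 1/(40K₀) contribute at most C to the integral in Theorem C. At any other point with ρ > 0, let r ∈ [K₀ρ, 2K₀ρ]. Then (2.3), Lemma 3 and a ≤ 1 give

$$a^q\le\varepsilon_0^{-1}(\theta+d)\,a^q\le C\big(\theta\,(H+d)^p+d\big)(x,r).$$

Consequently

$$\int_{B_{1/8}}\frac{a^q}{\rho^2}\le C+C\int_0^{1/20}\!\int_{B_{1/8}}\big(\theta\,(H+d)^p+d\big)\,dx\,\frac{dr}{r^3}.$$

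By Fubini's theorem,

$$r^{-2}\int_{B_{1/8}}\theta\,(H+d)^p(x,r)\,dx\le C\int_{B_{1/4}}(H+d)^p(x',2r)\,d\mu(x').$$

Now (5.1) and (3.5) finish the proof. ∎

**Proof of Theorem A.** By Lemma 1, (2.2) and a finite covering, it suffices to prove local bounds by C(1 + G) for admissible triples on B₁.

Since |∇ˡv|^{2/l} ≤ a^{2/l}ρ^{−2}, the first estimate is Theorem C with q = 2/l.

For the second, we may assume that ψ is supported in B_{1/16}. Since ρ is 1-Lipschitz, {ρ > 0} has a Whitney cover of bounded overlap by balls Bⁱ = B_{ρ(x_i)/100}(x_i). Let ψ_i be a subordinate partition of unity with |∇ψ_i| ≤ C/ρ(x_i). In distributions,

$$\nabla(\psi\nabla v)=\sum_i\nabla(\psi_i\psi\nabla v).$$

The i-th term is supported in Bⁱ, has mean zero, and is bounded by Cρ(x_i)^{−2} inf_{Bⁱ} a. It is thus a multiple of an atom, with Hardy norm at most C∫_{Bⁱ} aρ^{−2}. Sum over the balls meeting the support of ψ, and apply Theorem C with q = 1. ∎

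## 6. The energy identity

In this section l = 2.

**Proposition 7.** Let (v_j,τ_j,g_j) be admissible on B₂₀, with v_j smooth. Suppose that ∫g_j → 0 and $\mu_j\rightharpoonup\Theta\mathcal H^k\llcorner L$ with Θ > 0. Then Θ is the sum of the energies of finitely many bubbles of a subsequence of v_j, and the union of their images is connected.

*Proof.* **Choice of a slice.** By (3.3), ∫_{Q₃}|∇_y v_j|² → 0. By (3.2) and Lemma 5(i), M_j = ∫χ|∇v_j|²dz tends to Θ in L¹_loc. By (A3), all derivatives of v_j tend to 0 locally uniformly off L.

Combine these facts with the maximal inequality and with Theorem C for q = 1/2. We can choose y_j ∈ B₁ᵏ such that

$$\int_{D_1}|\nabla v_j(y_j,z)|^2dz\to\Theta,\qquad\int_{D_2}a_j^{1/2}\rho_j^{-2}(y_j,z)\,dz\le C,\tag{6.1}$$

$$\sup_{0<s\le1}s^{-k}\int_{B_s^k(y_j)\times D_3}\big(|\nabla_yv_j|^2+g_j\big)\to0.\tag{6.2}$$

From now on, functions of z are restrictions to this slice.

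**Bubbles.** Call a sequence z_j ∈ D₁ *concentrating* if liminf a_j(z_j) > 0, and put r_j = ρ_j(z_j). Lemma 2(b) gives ρ_j(z) ≤ |z| + o(1). Hence a_j → 0 away from z = 0. So a concentrating sequence has z_j → 0 and r_j → 0.

Rescale by r_j about (y_j,z_j) and pass to a subsequence. By (6.2) and Lemma 2(c), the measures converge to dy ⊗ λ. The measure λ on ℝ² is finite, by (A2).

The rescaled ρ_j converge locally uniformly to a function ρ_∞ with ρ_∞(0) = 1. By Lemma 2(a,b), its zero set is ℝᵏ × 𝒮, where 𝒮 is the set of atoms of λ. Each atom has mass at least cε₀, so 𝒮 is finite.

Off ℝᵏ × 𝒮, (A3) gives smooth subconvergence to a finite-energy harmonic map ω(z). It is nonconstant because liminf a_j(z_j) > 0. By (F3) it extends to S². Put

$$U_j(K)=\{z:|z-z_j|\le Kr_j,\ \rho_j(z)\ge r_j/K\}.$$

As j → ∞ and then K → ∞, the energy on U_j(K) tends to ∫|∇ω|². For fixed K, the image v_j(U_j(K)) lies within o(1) of ω(S²).

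Call two concentrating sequences *separated* if

$$r_j/r_j'+r_j'/r_j+|z_j-z_j'|/r_j\to\infty.$$

Their sets U_j(K) are then disjoint for large j. By (6.1) and (F3), a pairwise separated family has at most Θ/ε_N members. Choose a family of maximal cardinality over all subsequences, with bubbles ω_i and sets U_jⁱ(K). Define the neck

$$\mathcal N_j(K)=D_1\setminus\bigcup_iU_j^i(K).$$

For every ε > 0 there is K such that a_j ≤ ε on 𝒩_j(K) for all large j. Otherwise a diagonal argument would produce a further concentrating sequence, separated from all the chosen ones.

**No energy in the neck.** For such K, (6.1) gives

$$\int_{\mathcal N_j(K)}|\nabla v_j|^2\le\int_{\mathcal N_j(K)}a_j^2\rho_j^{-2}\le C\varepsilon^{3/2}.$$

Hence Θ = Σ_i ∫|∇ω_i|².

**No length in the neck.** By Vitali's lemma, there are disjoint discs D′ = D(z, ρ_j(z)/100), centred in 𝒩_j(K), whose fivefold dilates cover 𝒩_j(K). The image of such a dilate has diameter at most

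$$C\inf_{D'}a_j\le C\varepsilon^{1/2}\int_{D'}a_j^{1/2}\rho_j^{-2}.$$

By (6.1), v_j(𝒩_j(K)) is covered by sets of total diameter at most Cε^{1/2}.

Suppose that ⋃ω_i(S²) splits into nonempty compact sets Γ₁, Γ₂ at distance 3γ > 0. For large K and j, the continuous function dist(v_j,Γ₁) on D₁ takes every value in [γ,2γ]. It takes these values only on 𝒩_j(K). So γ ≤ Cε^{1/2}, which is false for small ε. ∎

**Proof of Theorem B.** Let

$$\mathcal Z=\Big\{x:\limsup_{r\to0}r^{-k}\,\mathcal D\big(\bar B_r(x)\times[t-r^2,t]\big)>0\Big\}.$$

For compact U′ ⊂ U, the hypothesis gives 𝒟(U′ × [t − s,t]) → 0 as s → 0. Vitali's covering lemma then gives $\mathcal H^k(\mathcal Z)=0$. By the Morrey bound in (F1), μ_t(𝒵) = 0.

*The density exists at every x ∉ 𝒵.* The monotonicity in (F1) passes to the limit in j. So

$$\gamma(x)=\lim_{r\to0}r^{-k}\int\varphi^2e^{-|x'-x|^2/4r^2}d\mu_{t-r^2}(x')$$

exists. Let μ′ be any limit of the measures r_i^{−k}μ_t(x + r_i·), with r_i → 0. By (2.1), the Morrey bound and x ∉ 𝒵, the same rescalings of $\mu_{t-s^2r_i^2}$ also tend to μ′, for each s > 0. The Morrey bound controls the Gaussian tails, so

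$$\int e^{-|x'|^2/4s^2}d\mu'(x')=\gamma(x)\,s^k\qquad\text{for all }s>0.$$

By uniqueness of the Laplace transform, μ′(B_s) = c_k γ(x)sᵏ. Thus μ_t has a k-density Θ(x) at x.

*Rectifiability.* Let Σ = {x ∉ 𝒵 : Θ(x) > 0}. Near any point outside 𝒵 ∪ Σ, the maps u_j(t) converge smoothly, by the form of (A3) proved in Lemma 1. So ν_t is concentrated on Σ. The measure |∇u(t)|²dx has zero k-density $\mathcal H^k$-almost everywhere. Hence (F4) applies, and $\nu_t=\Theta\mathcal H^k\llcorner\Sigma$ is rectifiable. At $\mathcal H^k$-a.e. x ∈ Σ, after a rotation, the blow-up of μ_t is $\Theta(x)\mathcal H^k\llcorner L$.

*Quantization.* Fix such an x. By a diagonal argument, choose r_i → 0 and j_i → ∞ so that the flows

$$\tilde u_i(x',s)=u_{j_i}(x+r_ix',\,t+r_i^2s)$$

satisfy

$$\int_{-3}^0\!\int_{B_3}|\partial_s\tilde u_i|^2\to0,\qquad|\nabla\tilde u_i(0)|^2dx'\rightharpoonup\Theta(x)\,\mathcal H^k\llcorner L.$$

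Their energies on B₃ are uniformly bounded, by (F1).

By Lemma 1 and (2.2), there are times s_i ∈ [−1,0] at which the slices are admissible on B₁ with ∫g_i → 0. By (2.1), their energy measures have the same limit $\Theta(x)\mathcal H^k\llcorner L$. Dilate B₁ to B₂₀ and apply Proposition 7. ∎
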